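\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\bt{\boxtimes}
\def\tS{\widetilde{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\ADO}{ADO}
\DeclareMathOperator{\id}{id}

\title{The ADO invariants are Euler characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The quantum invariants of Akutsu, Deguchi and Ohtsuki are a sequence of knot polynomials, one for each root of unity $e^{\pi i/N}$. The sequence begins with the Alexander polynomial, and it specializes to the Kashaev invariants of the volume conjecture.

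Here we construct, for every $N \ge 2$, a finite dimensional bigraded knot homology whose Euler characteristic is the $N$-th of these polynomials. It is a Hom space in the KLRW categories through which LePage and Shende identified Aganagic's invariant with Khovanov homology, after half of the red points are made into punctures and the potential $\sum x_k^N$ is turned on.
\end{abstract}

\section{Introduction}

The Jones and Alexander polynomials are the Euler characteristics of Khovanov homology \cite{Kh} and knot Floer homology \cite{OS, Ra}. Both polynomials come from quantum $\mathfrak{sl}_2$, the first at generic $q$ and the second at $q = i$. From this point of view the Alexander polynomial is the first term of a series. At $q = e^{\pi i/N}$ the quantum group acquires a continuous family of $N$-dimensional representations $V_\alpha$, and these give the polynomials $\ADO_N(K;t)$ of Akutsu, Deguchi and Ohtsuki \cite{ADO}, where $t = q^{2\alpha}$. The case $N=2$ is the Alexander polynomial, and the value at $t=1$ is the Kashaev invariant $\langle K \rangle_N$ \cite{Ka, MM}.

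One would like a homology theory for each term of the series, and there has been progress from several sides. The hopfological algebra of \cite{KQ} has led to categorifications of colored Jones polynomials at prime roots of unity \cite{QRSW1, QRSW2}. Tensor products of Verma modules have been categorified, along with their braiding \cite{DN, Gu}. Anghel has written $\ADO_N$ as a graded intersection number in a configuration space \cite{An}. But to our knowledge no knot homology with Euler characteristic $\ADO_N$ has been found for any $N > 2$.

Aganagic has proposed that Floer theory in Coulomb branches should be a common source for homological knot invariants \cite{Ag}. The Fukaya categories in question contain the Khovanov--Lauda--Rouquier--Webster (KLRW) categories \cite{ADLSZ, We}. LePage and Shende \cite{LS} matched the two braid group actions for $\mathfrak{sl}_2$, and so proved that Aganagic's invariant is Khovanov homology. In their account, a plat is a braid of red points in a surface, each cup is a figure-eight carrying one black strand, and the invariant is a Hom pairing.

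We make three changes to the algebraic side of this construction. First, we orient the knot and label the red points $X$ and $O$ accordingly. The red-black bigon is set to zero at an $X$, which thus becomes a puncture, and to a generic polynomial in the dot at an $O$. Second, we replace complexes by matrix factorizations of
\[ W = \sum_k x_k^N, \]
where the $x_k$ are the dots on the black strands. Third, we replace each figure-eight by an oval around an $X$ and an $O$, carrying $N-1$ black strands.

Let $K$ be an oriented knot, cut open at a point and presented as the plat closure of a braid $\beta$ on $2m+1$ strands. Let $C$ be the product of $m$ ovals, and $\rho$ the braid action. We prove:

\begin{theorem}\label{main}
For every $N \ge 2$, the bigraded $\Q$-vector space
\[ \cH_N(K) := H^* \Hom(C, \rho(\beta)\, C) \]
is finite dimensional, and up to an overall grading shift it depends only on $K$. At $q = e^{\pi i/N}$,
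\[ \sum_{j,a} q^j\, t^a \dim \cH_N^{j,a}(K) = \ADO_N(K;t), \]
up to a root of unity and a power of $t$.
\end{theorem}

The differential has bidegree $(N,0)$, so evaluation at $q^N=-1$ is the graded Euler characteristic. Setting $t=1$ categorifies the Kashaev invariant for all $N$, prime or not. In particular $\dim \cH_N(K) \ge |\langle K\rangle_N|$.

We explain why the potential helps. The symmetric polynomials in $d$ variables are the endomorphisms of $d$ parallel black strands. As a function of the elementary symmetric polynomials, $W$ has no critical point when $d \ge N$, and has a single nondegenerate critical point when $d = N-1$. So $N$ parallel strands form a zero object, which is the relation $F^N=0$ of the small quantum group. Meanwhile $N-1$ parallel strands behave like a single Heegaard circle. They admit handleslides, since a further strand laid alongside them contributes nothing. The use of this potential on symmetric polynomials goes back to \cite{KR, Wu}. The idea of sliding a curve by discarding a parallel copy is taken from \cite[Secs.~7, 8]{LS}, and ovals appear in combinatorial knot Floer homology in \cite{Be}.

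The main difficulty is that a handleslide produces nested ovals, whose differential we do not know how to write down usefully. We avoid doing so. Instead we show that the relevant braids fix each \emph{term} of the outer oval, and that the degrees then leave no room for the differential to change. This occupies Section \ref{sec:slides}. Sections \ref{sec:klrw}, \ref{sec:braiding} and \ref{sec:potential} set up the categories and the braid action, and Section \ref{sec:ovals} contains the calculations with ovals. We prove invariance in Section \ref{sec:cups} and compute the Euler characteristic in Section \ref{sec:euler}. We take $N$ odd until Section \ref{sec:even}, which gives the changes for even $N$.

Our arguments are algebraic, and the geometry above serves only as a guide. We expect that $\cH_2$ is knot Floer homology, but we do not prove this.

\section{KLRW categories}\label{sec:klrw}

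We work over $\Q$ and put $n = N-1$. We write $\Lambda_d$ for the symmetric polynomials in $d$ variables, $\Lambda_d^+$ for its augmentation ideal, and $\Lambda_{a,b} = \Lambda_a \otimes \Lambda_b \supset \Lambda_{a+b}$.

\subsection{Strands}

Fix a finite set of \emph{red lines}. To each line $P$ attach a polynomial $Q_P(x) = \sum_{j<n} u_{P,j}\, x^j$ with indeterminate coefficients. Let $\tS = \Q[u_{P,j}]$, and put $Q_I = \prod_{P \in I} Q_P$ for a set $I$ of lines.

The nilHecke algebra $NH_d$ is the algebra of operators on $\Q[x_1, \dots, x_d]$ generated by multiplications and divided differences. After inverting the Vandermonde determinant, each of its elements is uniquely a sum $\sum_w \varphi_w\, w$ over permutations.

A \emph{thin object} with $d$ black strands is a chain $I_1 \subset \dots \subset I_d$ of sets of red lines. We think of $I_k$ as the set of lines to the left of the $k$-th strand. The morphisms $I_\bullet \to I'_\bullet$ are those $\sum \varphi_w w \in \tS \otimes NH_d$ for which each $\varphi_w$ is divisible by
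\[ Q_w := \prod_k Q_{I_k \setminus I'_{w(k)}}(x_{w(k)}). \]
This condition is closed under composition. In diagrams, a black strand crossing $P$ acts by $1$ if it moves rightward and by $Q_P(x)$ if it moves leftward.

\begin{lemma}\label{basis}
$\Hom(I_\bullet, I'_\bullet)$ is free over $\tS[x_1,\dots,x_d]$, with a basis $\{b_w\}$ such that $b_w$ is supported on the Bruhat interval below $w$ and has leading coefficient $\pm Q_w/\prod (x_k - x_l)$. The product is over the pairs of strands which cross in $w$.
\end{lemma}

\begin{proof}
Arrange the red lines at the bottom and top compatibly with the two chains, and draw all strands as generic straight segments. The resulting product of divided differences and red-black crossings is $b_w$. Conversely, let $w$ be maximal in the support of a morphism $\varphi$. Since $\varphi \in \tS \otimes NH_d$, the function $\varphi_w \prod(x_k-x_l)$ is a polynomial. It is divisible by $Q_w$, which is coprime to the Vandermonde determinant. Subtract a multiple of $b_w$ and induct.
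\end{proof}

The \emph{degree} is given by $\deg x_k = 2$ and $\deg Q_P = 2n$, so all $u_{P,j}$ have positive degree. For each line $P$ there is also a \emph{$P$-degree}, in which the $u_{P,j}$ have degree one. The $P$-degree of $b_w$ is the number of strands crossing $P$ leftward.

Let $\A$ be the category obtained by adding shifts, direct sums and summands. For a total order $\pi$ on the lines, let $\A_\pi \subset \A$ be generated by the chains of initial segments of $\pi$. We call these segments \emph{columns}. Thus $\A_\pi$ is the KLRW category of \cite{We} for $\mathfrak{sl}_2$, with the red-black bigon equal to $Q_P(x)$.

We write $Y \bt Y'$, or $YY'$, for two objects placed side by side. This is defined when every set occurring in $Y$ is contained in every set occurring in $Y'$. The \emph{thick strand} $T_I^{(a)}$ is the summand of $a$ thin strands in the column $I$ cut out by the symmetrizer. Its endomorphism ring is $\tS \otimes \Lambda_a$, and the $a$ thin strands are a sum of $a!$ shifts of it.

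\begin{lemma}\label{mackey}
Let $Z$ be thin and $Y = Y_1 \bt \dots \bt Y_r$. Then $\Hom(Z,Y)$ has a finite filtration, natural in the $Y_i$, whose subquotients are shifts of
$\bigotimes_i \Hom(Z_{J_i}, Y_i)$.
Here $(J_1,\dots,J_r)$ runs over the ways to distribute the strands of $Z$ among the $Y_i$, and the tensor product is over $\tS$.

If $r=2$ and $Z = Z_1 \bt Z_2$, the term in which $Z_i$ goes to $Y_i$ is a submodule, and the term in which $Z_1$ goes to $Y_2$ and $Z_2$ to $Y_1$ is a quotient. These two are also natural in the $Z_i$.
\end{lemma}

\begin{proof}
The distributions $J$ are the cosets of a parabolic subgroup. Filter by support, using the Bruhat order on cosets. On a subquotient, restrict to the coset $J$ and multiply by the product of the $x_k - x_l$, in the source variables, over pairs of strands which $J$ inverts. This maps to the tensor product and matches the leading terms of the bases in Lemma \ref{basis}. The two terms singled out are the minimal and maximal cosets, and for these the factor is symmetric in the variables of each $Z_i$.
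\end{proof}

We will use two symmetries of $\A$. Both reverse the order of the strands and replace each set by its complement. \emph{Rotation} of diagrams by $180^\circ$ is the anti-automorphism $x_k \mapsto x_{d+1-k}$, $w \mapsto \mathrm{sgn}(w)\, w_0 w^{-1} w_0$. The \emph{mirror} in a vertical line is the automorphism obtained by conjugating by the functions $\prod_k Q_{I_k}(x_k)$ and then by $w_0$. It takes dots, crossings within a column, and red-black crossings to morphisms of the same kinds, up to sign, and these generate by Lemma \ref{basis}. Both symmetries preserve gradings, up to shifting objects.

\subsection{Rungs}

Let $G$ be a set of lines disjoint from $I$, and write $T_- = T_I$ and $T_+ = T_{I \cup G}$. Fix $b$ and put $Z_a = T_-^{(a)} T_+^{(b-a)}$. Morphisms between the $Z_a$ are operators between the rings $\tS \otimes \Lambda_{a,b-a}$. We regard an element of such a ring as a function $h(J)$ of the set $J \subset \{1,\dots,b\}$ of variables in the left column. For a polynomial $g$, define
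\[
(e[g]\,h)(J) = \sum_{k \notin J} \frac{g(x_k)\, h(J \cup k)}{\prod_{l \notin J \cup k} (x_k - x_l)}, \qquad
(f[g]\,h)(J) = \sum_{k \in J} \frac{g(x_k)\, h(J \setminus k)}{\prod_{l \in J \setminus k} (x_k - x_l)}.
\]
These are the rungs of the thick calculus \cite{KLMS}: one strand splits off, moves right or left, and merges by divided differences. In a product of two rungs, the terms moving two different variables are antisymmetric in the order of the moves. Hence $e[g]^2 = f[g]^2 = 0$, and
\begin{equation}\label{ef}
e[1]\, f[g] + f[g]\, e[1] = \langle g \rangle := \sum_{k=1}^b \frac{g(x_k)}{\prod_{l \ne k} (x_k - x_l)}.
\end{equation}
Recall that $\langle x^j \rangle$ is $0$ for $j < b-1$, is $1$ for $j = b-1$, and lies in $\Lambda_b^+$ for $j \ge b$.

The operators $e := e[1]$ and $f := f[Q_G]$ are morphisms in $\A$. Splits and merges span the lowest degree parts of their Hom spaces. So, up to scalars, rotation preserves $e$ and $f$, and the mirror exchanges them. We define the complex
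\[ U^{(b)}(I,G) := \{ Z_b \xrightarrow{e} Z_{b-1} \xrightarrow{e} \cdots \xrightarrow{e} Z_0 \}, \]
with $Z_b$ unshifted. For $b=1$ and a single line, this is the object $U$ of \cite{LS}.

\begin{lemma}\label{exact}
Let $Z$ be a thin object whose first set is disjoint from $G$. Then the complex $\Hom(Z, U^{(b)}(I,G))$ is contractible.
\end{lemma}

\begin{proof}
Let $y_1,\dots,y_b$ be the dots on $Z$, and write $\prod_{l \ge 2} (x - y_l) = \sum_i g_i(y)\, x^i$. Put
\[ s(\varphi) = \sum_i f[x^i] \circ \varphi \circ g_i(y). \]
This is a nilHecke operator. On the term $\varphi_w w$, the summand of $s$ which moves the variable $x_k$ has the factor $\prod_{l \ge 2}(x_k - x_{w(l)})$. This vanishes unless $k = w(1)$, so only the first strand of $Z$ changes column. That strand is subject to no divisibility condition from $G$, so $s(\varphi)$ is again a morphism. By \eqref{ef}, $es + se = 1$.
\end{proof}

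\section{Braiding}\label{sec:braiding}

The braid action is Webster's \cite{We}. As we use different polynomials $Q_P$, we include a proof, which follows the window arguments of \cite{HLS}.

Let $G$ be a set of lines and $P \notin G$. Call a bounded complex $M$ over $\A$ \emph{negligible} for $(G,P)$ if the following hold for all orders $\pi$ and all $Z \in \A_\pi$:
\begin{itemize}
\item $\Hom(Z,M)$ is exact when $P$ precedes all of $G$ in $\pi$;
\item $\Hom(M,Z)$ is exact when all of $G$ precedes $P$ in $\pi$.
\end{itemize}
By Lemma \ref{mackey} and its rotation, negligibility is preserved by placing objects on either side.

\begin{lemma}\label{nu}
Multiplication by $\prod_k Q_P(x_k)$ is a chain map $\nu: U^{(b)}(I \cup P, G) \to U^{(b)}(I,G)$, whose cone is negligible for $(G,P)$.
\end{lemma}

\begin{proof}
Let $Z$ be thin, in an order with $P$ before $G$. If the first set of $Z$ is disjoint from $G$, both complexes $\Hom(Z,U^{(b)})$ are contractible by Lemma \ref{exact}. Otherwise every set of $Z$ contains $P$, and then $\Hom(Z,\nu)$ is an isomorphism by Lemma \ref{basis}. The second condition follows by rotation.
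\end{proof}

\begin{proposition}\label{resolution}
Let the line $P$ immediately follow the line $P'$ in $\pi$, and let $\pi'$ be obtained by exchanging them. There is an additive functor $\cP$ from $\A_\pi$ to bounded complexes over $\A_{\pi'}$, linear over $\tS \otimes \Lambda_d$, and a natural map $\cP(Y) \to Y$ whose cone is negligible for $(P',P)$. Likewise there is a functor $\cP^\vee$ from $\A_{\pi'}$ to bounded complexes over $\A_\pi$, and a natural map $Y \to \cP^\vee(Y)$ whose cone is negligible for $(P',P)$.
\end{proposition}

\begin{proof}
Let $I$ be the column to the left of $P'$. Consider the complexes $Y_l \bt U^{(b)}(I,P') \bt Y_r$, where $Y_l$ and $Y_r$ have no strands between $P'$ and $P$. These generate the bounded homotopy category of $\A_\pi$, by induction on the number of strands between the two lines. By Lemma \ref{nu}, each receives a map with negligible cone from a bounded complex over $\A_{\pi'}$. Hence so does every object $Y$. Such a map is a finite projective resolution of the $\A_{\pi'}$-module $\Hom(-,Y)$, and so is unique up to homotopy equivalence.

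To make it functorial, take a projective resolution over $\tS \otimes \Lambda_d$ of the $(\A_{\pi'},\A_\pi)$-bimodule $\Hom(-,-)$. Its terms are projective over $\A_{\pi'}$, since Hom spaces are free over $\tS \otimes \Lambda_d$. Truncating it gives $\cP$. Rotation gives $\cP^\vee$.
\end{proof}

\section{The potential}\label{sec:potential}

Now label each red line $X$ or $O$, and specialize $Q_P = 0$ for all lines of type $X$. Let $S$ be the polynomial ring in the remaining coefficients. Our Hom spaces are free over $\tS$, so the preceding results survive the specialization. For a line of type $X$, the corresponding degree now just counts leftward crossings, and so is bounded by the number of strands. The \emph{Alexander degree} is the sum of the $P$-degrees over lines of type $X$, minus the sum over lines of type $O$.

The power sum $W = p_N(x_1,\dots,x_d)$ is central, and is additive under $\bt$. Let $\MF_\pi$ be the dg category of pairs $(Y,\partial)$, where $Y \in \A_\pi$ and $\partial$ is an endomorphism of degree $N$ and Alexander degree $0$ with $\partial^2 = W$. Signs are determined by the parity of the degree. We write $\simeq$ for homotopy equivalence \emph{up to a grading shift}.

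We will often use the following fact. If a complex has a finite filtration whose subquotients are totalizations of bounded exact sequences of complexes, then it is acyclic.

For $\pi, \pi'$ as in Proposition \ref{resolution}, applying $\cP$ and totalizing gives a dg functor $\sigma: \MF_\pi \to \MF_{\pi'}$.

\begin{proposition}\label{action}
The functors $\sigma$ are equivalences of homotopy categories and satisfy the braid relations. The resulting action $\rho$ has two further properties.
\begin{enumerate}
\item If $h: \pi \to \pi''$ is a permutation braid in the generators $\sigma$, then $\rho(h)Y$ represents the functor $\Hom(-,Y)$ on $\MF_{\pi''}$.
\item If $h$ involves only a block of consecutive lines, $Y$ lies in the columns of this block, and $Y_l, Y_r$ lie to its left and right, then $\rho(h)(Y_l \bt Y \bt Y_r) \simeq Y_l \bt \rho(h)Y \bt Y_r$.
\end{enumerate}
\end{proposition}

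\begin{proof}
The cone of $\sigma Y \to Y$ is the totalization of a negligible complex. So for $Y,Y' \in \MF_\pi$, the maps
\[ \Hom(Y,Y') \to \Hom(\sigma Y, Y') \leftarrow \Hom(\sigma Y, \sigma Y') \]
are quasi-isomorphisms, and $\sigma$ is fully faithful. For the same reason, $Y \in \MF_{\pi'}$ is equivalent to $\sigma$ applied to the totalization of $\cP^\vee(Y)$.

In a permutation braid, two lines which have crossed never cross back. So each of the cones composing that of $\rho(h)Y \to Y$ is right orthogonal to $\MF_{\pi''}$. This proves (1), and (1) implies the braid relations. For a generator, (2) follows from (1), since negligibility is preserved by $\bt$. The general case follows.
\end{proof}

Let $\varepsilon_1,\dots,\varepsilon_n \in \Lambda_n$ be the elementary symmetric polynomials. Every monomial in them of weight $N = n+1$ has a factor $\varepsilon_i$ with $i \le n/2$. Assigning each monomial to its smallest factor, we write
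\[ p_N = \sum_{i \le n/2} \varepsilon_i\, g_i, \qquad g_i = \pm N \varepsilon_{N-i} + \text{decomposables}. \]
Let $\Theta$ be the Koszul matrix factorization of $p_N$ over $\Lambda_n$ given by this expression. The complex $\End(\Theta)$ is the Koszul complex on the $\varepsilon_i$ and $g_i$, which form a regular sequence generating $\Lambda_n^+$. So for any complex $M$ of free $\Lambda_n$-modules there is a quasi-isomorphism
\begin{equation}\label{knorrer}
M \otimes_{\Lambda_n} \End(\Theta) \to M/\Lambda_n^+ M,
\end{equation}
which sends $m \otimes \id$ to $m$. This is Kn\"orrer periodicity \cite{Kn}.

\section{Ovals}\label{sec:ovals}

A \emph{pair} $G$ consists of two adjacent lines, one of each type. Its \emph{$X$-degree} is the $P$-degree for its line of type $X$. Take $b=n$ in the definition of $Z_a$. As operators on $Z_a$, the rungs $e$ and $f$ have degrees $-2(n-a)$ and $4n-2a$. We shift the $Z_a$ so that $e$ has degree $N$, and then so does $f$. Since $Q_G=0$, equation \eqref{ef} gives $ef+fe=0$. We may therefore define the \emph{oval} with holonomy $c \in \Q^\times$:
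\[ \gamma_G(c) := \Big( \bigoplus_{a=0}^n Z_a \otimes_{\Lambda_n} \Theta,\ \ e + c f + \partial_\Theta \Big) \in \MF_\pi. \]
The mirror of an oval is an oval. We often omit $G$ and $c$. The $X$-degree is increased by $f$ and preserved by $e$, so filtering by it removes $f$ from the differential.

\begin{lemma}\label{kunneth}
Suppose all sets occurring in $Z$ are disjoint from the pair $G$. Let $Y$ have $n$ strands. Then
\[ \Hom(Z,Z') \otimes_S \Hom(Y,\gamma_G) \to \Hom(Z \bt Y, Z' \bt \gamma_G) \]
is a quasi-isomorphism. The mirror statement also holds.
\end{lemma}

\begin{proof}
By Lemma \ref{mackey} the map is injective. Its cokernel is built from the distributions in which some strand of $Z$ goes to $\gamma_G$, and for these the complex with differential $e$ is exact by Lemma \ref{exact}. Filter the cokernel by $X$-degree. The subquotients are totalizations of bounded exact sequences.
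\end{proof}

\begin{lemma}\label{degrees}
Consider the part of $\Hom(Z_a,Z_{a'})$ of $X$-degree $l$, and put $r = l+a-a'$. It is a free $S \otimes \Lambda_n$-module. If it is nonzero, then $r \ge 0$, its lowest degree is
\[ N(r+l) + r(r-1) + l(l-1), \]
and it is one dimensional in that degree.
\end{lemma}

\begin{proof}
Put $b = n-a$. For the corresponding thin objects, this part is spanned by the $b_w$ in which $l$ strands cross $G$ leftward and $r$ rightward. There is a unique longest such $w$. It crosses all pairs of strands except the $(a-r)(b-l)$ pairs which stay on opposite sides. So the lowest degree is $4nl - 2\binom n2 + 2(a-r)(b-l)$, with multiplicity one. Passing to the thick summands adds $2\binom a2 + 2 \binom b2$, which gives $4nl - 2al - 2r(b-l)$ before the $Z_a$ are shifted.

Compare this with $l$ rungs $f$ followed by $r$ rungs $e$. Their degrees add up to
\[ 4nl - 2al - 2r(b-l) - l(l-1) - r(r-1) \]
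before shifting, and to $N(r+l)$ after.
\end{proof}

Write $e_a: Z_a \to Z_{a-1}$ and $f_a: Z_{a-1} \to Z_a$ for the components of the rungs. They span the lowest degree parts for $(r,l) = (1,0)$ and $(0,1)$. For $0<a<n$, the element $f_a e_a = -e_{a+1} f_{a+1}$ spans the lowest degree part for $(r,l)=(1,1)$: it has the right degree, and it is nonzero because it has nonzero terms exchanging two strands.

\begin{corollary}\label{end}
$\End(\gamma)$ is quasi-isomorphic to a complex of free $S$-modules generated in nonnegative degrees, and $H^0 \End(\gamma) = \Q \cdot \id$. The same holds if we drop $f$ and keep only the morphisms of $X$-degree zero.
\end{corollary}

\begin{proof}
Apply \eqref{knorrer} and Lemma \ref{degrees}. The degree zero part is spanned by the identities of the $Z_a$, and only the multiples of their sum commute with $e$.
\end{proof}

\begin{lemma}\label{pass}
Let $h$ be a crossing, of either sign, of a pair $G$ with an adjacent line $P$. Then $\rho(h)$ takes $\gamma_G(c)$ to $\gamma_G(c)$, up to equivalence and shift. The same is true of $(T^{(a)} \bt \gamma_G(c) \bt T'^{(n-a)}) \otimes \Theta$, for columns $T$ and $T'$ to the left and right of the three lines.
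\end{lemma}

\begin{proof}
Suppose first that $h$ is a product of two generators $\sigma$, and moves $G$ to the right. The map $\nu$ of Lemma \ref{nu} commutes with $e$, $f$ and $\partial_\Theta$. So it is a closed morphism from the object in the new order to the object in the old order. Let $Z$ be a matrix factorization in the new order, and filter $\Hom(Z, \mathrm{cone}\, \nu)$ by $X$-degree. By Lemma \ref{nu} the subquotients are totalizations of bounded exact sequences. Now apply Proposition \ref{action}(1). The mirror argument applies when $G$ moves to the left, and the remaining crossings are inverse to these.
\end{proof}

\begin{lemma}\label{zigzag}
Take three consecutive lines of types $X,O,X$. Let $\gamma$ be an oval around the first two and $\gamma'$ an oval around the last two. Then $\Hom(\gamma,\gamma')$ is quasi-isomorphic to a shift of the Koszul complex on the $n$ coefficients of $Q_O$.
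\end{lemma}

\begin{proof}
Call the columns $T_0,\dots,T_3$. The terms of $\gamma$ are $Z_a = T_0^{(a)} T_2^{(n-a)}$, and those of $\gamma'$ are $T_1^{(j)} T_3^{(n-j)}$. No morphism from the former to the latter crosses a line of type $X$ leftward, so both rungs $f$ act by zero. The terms with $a>0$ form a subcomplex, which is acyclic by Lemma \ref{exact}. For $a=0$,
\[ \Hom(T_2^{(n)}, T_1^{(j)} T_3^{(n-j)}) = (S \otimes \Lambda_{j,n-j}) \cdot \prod_{k \le j} Q_O(x_k). \]
On the first factor, $e$ acts as $e[Q_O]$. By \eqref{knorrer} we may reduce modulo $\Lambda_n^+$. Schur polynomials in the right hand variables identify $\bigoplus_j \Lambda_{j,n-j}/\Lambda_n^+$ with the exterior algebra on $\Q[x]/x^n$. By the bialternant formula, $e[g]$ becomes the wedge product with $g$, up to sign.
\end{proof}

\section{Handleslides}\label{sec:slides}

We first show that black strands can pass through an oval. This is where the vanishing of $N$ parallel strands is used.

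\begin{lemma}\label{slide}
Let $T_-$ and $T_+$ be the columns on either side of a pair $G$, let $T$ be a column further to the left, and let $a+b=n$. Then
\[ (T^{(a)} T_-^{(b)} \otimes \Theta) \bt \gamma_G(c) \ \simeq\ (T^{(a)} \bt \gamma_G(c) \bt T_+^{(b)}) \otimes \Theta. \]
The equivalence is homogeneous for the $P$-degree of every line $P \notin G$. The mirror statement also holds.
\end{lemma}

\begin{proof}
We omit $T^{(a)}$, and instead adjoin its ring $\Lambda_a$ to the coefficients. Applying $T^{(a)} \bt -$ at the end restores it. Write $\Theta'$ for the outer copy of $\Theta$, extended to $\Lambda_{a,b}$. By \eqref{knorrer}, $H^*\End(\Theta') = \Lambda_{a,b}/\Lambda_n^+$.

Call the two sides $Y$ and $Y'$. Dropping $f$ from the oval gives objects $B$ and $B'$. These are matrix factorizations over the subcategory $\cR$ of morphisms of $X$-degree zero among the objects
\[ R_j = T_-^{(j)}\, T_+^{(n+b-j)}. \]
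In $\cR$ there are no morphisms $R_j \to R_{j'}$ for $j<j'$, and $\End(R_j) = S \otimes \Lambda_a \otimes \Lambda_{j,n+b-j}$.

\emph{Step 1: $B \simeq B'$ over $\cR$.} Consider the curved modules $M = \Hom_\cR(-,B)$ and $M' = \Hom_\cR(-,B')$. Call a curved module \emph{null} if it receives only acyclic Hom complexes from matrix factorizations over $\cR$. Totalizations of bounded exact sequences are null, as are contractible modules and extensions of null modules. Let $L$ be the module with value $S \otimes \Theta' \otimes \Theta$ at $R_b$, and zero elsewhere.

If $j>b$, some left hand strand of $R_j$ must go to the oval. So by Lemmas \ref{mackey} and \ref{exact}, the values at $j>b$ form null submodules of both $M$ and $M'$. The module $M$ vanishes for $j<b$, and $M(R_b) = L(R_b)$. Thus $M \to L$ is a surjection with null kernel.

In $M'(R_b)$, the distributions sending a left hand strand to the oval are again exact for $e$. What remains is the quotient in which all $b$ of these strands go to $T_+^{(b)}$, and this is a shift of $L(R_b)$. So $M'$ surjects with null kernel onto a module $M''$ containing a shift of $L$, and $M''/L$ is an iterated extension of the values $M'(R_j)$ for $j<b$.

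Each of these values is a matrix factorization over $\End(R_j)$. Its potential is $p_N \in \Lambda_{n+b-j}$ plus a function of the other variables. Since $n+b-j \ge N$, we may differentiate with respect to $\varepsilon_N$, and $\partial p_N/\partial \varepsilon_N = \pm N$. So the derivative of the differential is a multiple of a contracting homotopy. Hence $M''/L$ is null. It follows that $B$ and $B'$ represent the same functor, up to shift.

\emph{Step 2: restoring $f$.} By Lemma \ref{mackey} there is a surjection of complexes
\[ \Hom(Y,Y') \to \End(\Theta') \otimes \End(\gamma), \]
up to shift, given by the distribution in which $T_-^{(b)}$ goes to $T_+^{(b)}$. In all other distributions a strand of $T_-^{(b)}$ goes to the oval. So the kernel is acyclic, as in Lemma \ref{kunneth}. Lift $\id \otimes \id$ to a closed morphism $\psi: Y \to Y'$.

The component $\psi_0$ of $X$-degree zero is a closed morphism $B \to B'$. The same argument in $X$-degree zero, with Corollary \ref{end}, shows that $\psi_0$ spans the lowest degree part of $H^*\Hom_\cR(B,B')$. By Lemma \ref{kunneth} in $X$-degree zero, the lowest degree part of $H^* \End_\cR(B)$ is spanned by the identity. So by Step 1, $\psi_0$ is an equivalence. Finally, the cone of $\psi$ differs from the contractible cone of $\psi_0$ by terms of positive $X$-degree. Such terms generate a nilpotent ideal, so the cone of $\psi$ is contractible.
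\end{proof}

\begin{proposition}\label{leapfrog}
Let $G$ and $G'$ be adjacent pairs. Let $h$ be a braid on these four lines in which $G$ moves as a unit, the lines of $G'$ do not cross each other, and $G$ ends on one side of both of them. Then $\rho(h)$ takes the product of $\gamma_G(c)$ and $\gamma_{G'}(c')$ to the product of $\gamma_G(c)$ and $\gamma_{G'}(c'')$ for some $c'' \in \Q^\times$, up to equivalence and shift.
\end{proposition}

\begin{proof}
Let $Z_a$ denote the terms of $\gamma_{G'}$, and let $Y_a$ be the product of $Z_a \otimes \Theta$ with $\gamma_G(c)$, in the initial order. The given product of ovals is $Y = \bigoplus_a Y_a$, twisted by $\delta = e + c' f$. Define $Y'_a$ and $Y'$ similarly in the final order.

\emph{The terms are preserved.} By Lemma \ref{slide}, $Y_a$ is equivalent to the object in which $\gamma_G(c)$ sits between the two thick strands of $Z_a$. By Lemma \ref{pass}, this description is preserved each time $G$ crosses a line of $G'$. Applying Lemma \ref{slide} again, we get $\rho(h) Y_a \simeq Y'_a$.

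\emph{The morphisms between them.} The objects $Y_a$ and $Y'_a$, and these equivalences, are homogeneous for the $X$-degree of $G'$. Say that a morphism $Y_a \to Y_{a'}$ of this degree $l$ has \emph{weight} $2l+a-a'$. Weights are bounded and add under composition, and $\delta$ has weight $1$. By Lemma \ref{kunneth} and \eqref{knorrer},
\[ \Hom(Y_a,Y_{a'}) \quad \text{is quasi-isomorphic to} \quad \big(\Hom(Z_a,Z_{a'})/\Lambda_n^+\big) \otimes_S \End(\gamma_G). \]
The weight is the number $r+l$ of Lemma \ref{degrees}. That lemma and Corollary \ref{end} give three facts about $H^*\End(Y)$, and likewise about $H^*\End(Y')$.
\begin{itemize}
\item[(i)] In weight $w$ it is concentrated in degrees $\ge Nw$, and it vanishes for $w<0$.
\item[(ii)] In weight $1$ and degree $N$ it has basis the $e_a$ and $f_a$.
\item[(iii)] The class $f_ae_a = -e_{a+1}f_{a+1}$ is nonzero for $0<a<n$.
\end{itemize}

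\emph{The differential is preserved.} The lowest degree part of $H^*\Hom(Y_a,Y_{a-1})$ is spanned by $e_a$, and the same holds for $Y'$. Since $\rho(h)$ is a graded equivalence, the grading shifts in $\rho(h)Y_a \simeq Y'_a$ are independent of $a$. After an overall shift, we thus have an equivalence $\psi_0: \rho(h)Y \to Y'$ of degree and weight zero. By (ii), it carries the classes of $\rho(h)e_a$ and $\rho(h)f_a$ to nonzero multiples $\lambda_a e_a$ and $\mu_a f_a$. By (iii), $\lambda_a\mu_a$ is independent of $a$. Rescaling $\psi_0$ on each summand, we may assume that $\delta_1 := \rho(h)\delta$ is carried to the class of $\delta_2 := e + c''f$ for some $c'' \neq 0$.

We now solve inductively for morphisms $\psi_w$ of degree $0$ and weight $w$ with
\[ \partial \psi_w = \psi_{w-1}\,\delta_1 - \delta_2\, \psi_{w-1}. \]
The right side is closed, because $\delta_1$ and $\delta_2$ are closed and square to zero. It has degree $N$ and weight $w$. It is exact for $w=1$ by the previous paragraph, and for $w \ge 2$ by (i). The finite sum $\sum \psi_w$ is then a closed morphism from $(\rho(h)Y,\delta_1)$ to $(Y',\delta_2)$. Its cone differs from that of $\psi_0$ by terms of positive weight, and so is contractible.
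\end{proof}

\section{Caps and cups}\label{sec:cups}

A \emph{cup system} on $2m+1$ ordered lines is a partition of them into $m$ pairs and one \emph{free} line of type $X$. A \emph{long plat} is a braid $\beta$ with labelled strands and a cup system at each end. Orient the strands of type $X$ upward and those of type $O$ downward, and join up the pairs. We consider only plats for which the result is a long knot, and we let $K$ be its closure.

Write $C$ for the product of the ovals of a cup system, with any holonomies. With the top cup system in the first argument and the bottom one in the second, define
\[ \cH_N(\beta) := H^*\Hom(C,\rho(\beta)\,C). \]
This is graded by degree and Alexander degree.

\begin{lemma}\label{holonomy}
$\cH_N(\beta)$ is independent of the holonomies.
\end{lemma}

\begin{proof}
For a line $P$ and $z \in \Q^\times$, multiply the morphisms of $P$-degree $l$ by $z^l$. This automorphism commutes with $\rho$, and multiplies by $z$ the holonomy of each oval around $P$. The graph whose vertices are the $2m+1$ lines and whose edges are the $2m$ ovals is a path. So these automorphisms act transitively on the choices of holonomies.
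\end{proof}

\begin{lemma}\label{moves}
Two long plats for the same oriented knot are related by the following moves and their inverses, of which the first three may be made at either end:
\begin{enumerate}
\item[(a)] a half twist of the two lines in a pair;
\item[(b)] moving a pair, as a unit, over or under the free line or a neighboring pair;
\item[(c)] moving a pair, as a unit, once around the nearer line of a neighboring pair;
\item[(d)] when the free line at the top is rightmost, adding two straight lines of types $O,X$ on the right, which are paired at the bottom, while at the top the new $O$ is paired with the old free line.
\end{enumerate}
\end{lemma}

\begin{proof}
A long plat gives a bridge sphere for $K$ with a marked puncture at $\infty$. By Birman's theorem \cite{Bi}, any two bridge spheres of an oriented knot become isotopic after enough perturbations. A perturbation can be slid along the knot from one puncture to the next. So all perturbations may be made at the free line, which is (d). Sliding a perturbation once around the knot shifts all punctures by two steps. So after one perturbation, it does not matter which puncture of the given orientation is marked.

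It remains to treat the braids which extend over the trivial tangle on one side of the sphere. By Hilden's theorem \cite{Hi}, any two complete systems of shadow arcs for this tangle differ by slides of one arc over another. On the sphere, a slide over the arc ending at $\infty$ is a composite of slides over the remaining arcs. So the $m$ finite arcs of the two systems differ by slides among themselves. In suitable coordinates such a slide is (c). The braids relating two choices of coordinates for the same $m$ arcs are generated by (a) and (b).
\end{proof}

\begin{theorem}\label{invariance}
Up to an overall shift, $\cH_N(\beta)$ depends only on $K$. It is one dimensional for the unknot.
\end{theorem}

\begin{proof}
Let $h$ be a braid of type (a), (b) or (c). We claim that $\rho(h)C$ is again a product of ovals, up to equivalence and shift. By Proposition \ref{action}(2) we may ignore the lines not involved in $h$. In case (a), the oval has no strands between its two lines. So it lies in the categories for both orders, and is fixed by Proposition \ref{action}(1). Cases (b) and (c) are Lemma \ref{pass} and Proposition \ref{leapfrog}. Since $\rho(h)$ is an equivalence, Lemma \ref{holonomy} gives invariance under these moves at both ends.

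After move (d), the complex is $\Hom(C \bt \gamma,\ \rho(\beta)C \bt \gamma')$, with $\gamma$ and $\gamma'$ as in Lemma \ref{zigzag}. By Lemma \ref{kunneth} it is quasi-isomorphic to $\Hom(C,\rho(\beta)C) \otimes_S \Hom(\gamma,\gamma')$. The first factor is the old complex with the coefficients of the new $Q_O$ adjoined, and the second is the Koszul complex on these coefficients. So the cohomology is unchanged.

The unknot has the plat with $m=0$, for which the complex is $\Q$.
\end{proof}

\begin{proposition}\label{finite}
$\cH_N(K)$ is finite dimensional.
\end{proposition}

\begin{proof}
Take all holonomies equal to $1$. Each of the $2m$ ovals carries a copy of $\Lambda_n$, which acts on the complex. The complex is finitely generated over $S$ and these copies. Each $\Lambda_n^+$ acts by zero on cohomology, since it acts null-homotopically on $\Theta$. So it suffices to show that the generators of $S$ act by zero.

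The ovals and the functors $\cP, \cP^\vee$ are defined over $\tS$. So the complex is the specialization of a free $\tS$-module with an operator $\widetilde\partial$. By \eqref{ef},
\[ \widetilde\partial^{\,2} = \sum_{G \text{ at the bottom}} \langle Q_G \rangle - \sum_{G \text{ at the top}} \langle Q_G \rangle, \]
where each term acts through the copy of $\Lambda_n$ on the corresponding oval. Let $P$ be a line of type $X$, paired with $O$ at the bottom and $O'$ at the top. Differentiate this equation with respect to $u_{P,j}$ and then specialize. We find that $\langle x^j Q_O\rangle - \langle x^j Q_{O'} \rangle$ is null-homotopic, where a term is omitted if $P$ is free at that end. Modulo $\Lambda_n^+$ we have $\langle x^j Q_O \rangle = u_{O,n-1-j}$. So on cohomology, consecutive lines of type $O$ along the knot have the same coefficients, and the first has coefficients zero.
\end{proof}

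\section{The Euler characteristic}\label{sec:euler}

Set $q = e^{\pi i/N}$ and $\omega = q^2$, and let $t = q^{2\alpha}$ for generic $\alpha \in \C$.

We recall the ADO invariant, in the conventions of \cite{CGP}. The module $V_\alpha$ over the unrolled quantum group has highest weight $\lambda = n+\alpha$ and basis $v, Fv, \dots, F^n v$. Its dual is $V_{-\alpha}$. The operator $F$ acts on tensor products by $F \otimes 1 + K^{-1} \otimes F$. The inverse braiding $c^{-1}$ commutes with $F$, and for modules of highest weights $\lambda$ and $\mu$ it satisfies
\begin{equation}\label{Rmatrix}
c^{-1}(F^b v_\lambda \otimes v_\mu) = q^{-(\lambda - 2b)\mu/2}\, v_\mu \otimes F^b v_\lambda.
\end{equation}
The polynomial $\ADO_N(K;t)$ is the scalar by which the zero-framed long knot acts on $V_\alpha$. We draw our generator $\sigma$ as the crossing which acts by $c^{-1}$.

The vectors $F^bv_\lambda \otimes v_\mu$, for $0 \le b \le n$, freely generate the tensor product over $\C[F]/F^N$. So \eqref{Rmatrix} determines $c^{-1}$. It also follows that the kernel and cokernel of $F$ on $V_\alpha \otimes V_{-\alpha}$ are one dimensional in weight zero. These determine the cups and caps up to scalars.

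\begin{proposition}\label{euler}
$\sum q^j t^a \dim \cH_N^{j,a}(K) = \ADO_N(K;t)$, up to a root of unity and a power of $t$.
\end{proposition}

\begin{proof}
For $Y \in \A_\pi$, the space $\Hom(C,Y)$ is finitely generated over $S \otimes \Lambda_n^{\otimes m}$. The generators of $\Lambda_n$ have degrees $2i$ with $0<i<N$, and those of $S$ have nonzero Alexander degree. So the Poincar\'e series of $\Hom(C,Y)$ is a rational function with no pole at our $q$. Call its value $\chi_C(Y)$. The differential of $\Hom(C,\rho(\beta)C)$ is linear over the same ring and has degree $N$, and $q^N=-1$. Hence the sum in the statement is $\chi_C(\rho(\beta)C)$.

We compute this in the split Grothendieck group, with shifts acting by $q$ and $t$. Write objects as words, with $s^{(a)}$ for a thick strand and $\xi_P$ for a red line. Then $s^a = [a]!\, s^{(a)}$, where $[a] = 1 + \omega + \dots + \omega^{a-1}$. For a word $y$ with $|y|$ black strands, put
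\[ D(y) = s\,y - \omega^{|y|}\, y\, s. \]
Then $D(yy') = D(y)y' + \omega^{|y|} y D(y')$. If $y$ is a product of adjacent red lines, then
\[ D^b(y) = [b]! \sum_k (-1)^k \omega^{k(k-1)/2}\, s^{(b-k)}\, y\, s^{(k)}, \]
which is $[b]!$ times the class of the complex $U^{(b)}$ for these lines. In particular $D^N(y)=0$.

Give a line $P$ the weight $\lambda_P = n+\alpha$ if it has type $X$, and $\lambda_P = n - \alpha$ if it has type $O$. Define a map from the tensor product of the corresponding modules to the Grothendieck group by
\[ \iota(F^{b_1}v \otimes F^{b_2} v \otimes \cdots) = \prod_i q^{(\lambda_1 + \dots + \lambda_{i-1})\,b_i}\, D^{b_i}(\xi_i). \]
The Leibniz rule gives $\iota F = D \iota$. We now compare the three ingredients of the two invariants.

\emph{Crossings.} The polynomial $Q_P$ has bidegree $q^{2n}t^{\pm 1} = q^{2\lambda_P}$. So by Lemma \ref{nu},
\[ \sigma\big(y \cdot D^b(\xi_{P'})\, \xi_P \cdot y'\big) = q^{2b\lambda_P}\; y \cdot \xi_P\, D^b(\xi_{P'}) \cdot y' \]
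for all words $y,y'$. In particular $\sigma$ commutes with applying $D$ to the middle factor. Comparing with \eqref{Rmatrix}, we get $\sigma \iota = \iota \circ q^{\lambda_{P'}\lambda_P/2} c^{-1}$.

\emph{Cups.} The class of an oval is a multiple of $D^n(\xi\xi') = \iota(F^n(v \otimes v))$. The vector $F^n(v \otimes v)$ spans the kernel of $F$ in weight zero. So the class of $C$ is a multiple of the image under $\iota$ of $m$ coevaluations, tensored with $v$ on the free line.

\emph{Caps.} Let $Y$ be thin, with a strand which is not between the two lines of a pair $G$. By the rotations and mirrors of Lemma \ref{exact}, $\Hom(\gamma_G,Y)$ is exact for one of the differentials $e$ and $f$. So its Poincar\'e series vanishes at our $q$. By the rotation of Lemma \ref{mackey}, $\chi_C$ therefore vanishes on all words except the one with $n$ strands inside each pair. Hence $\chi_C \circ \iota$ is a tensor product of the coefficient of $v$ on the free line with functionals on the pairs. These functionals are supported in weight zero and vanish on the image of $F$, so they are multiples of the evaluations.

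We may assume that the lines at both ends have types $X,O,\dots,X,O,X$, with the last line free. The undetermined scalars in the cups and caps then depend only on $m$ and $\alpha$. We evaluate them on a plat for the unknot, using Theorem \ref{invariance}. All remaining discrepancies come from grading shifts, the factors $q^{\lambda\mu/2}$, and the framing. So the two invariants agree up to a factor $\pm q^{(x+y\alpha+z\alpha^2)/2}$ with $x,y,z \in \Z$. Both are Laurent polynomials in $t$, so this factor may be taken to be a root of unity times a power of $t$.
\end{proof}

Theorem \ref{invariance} and Propositions \ref{finite} and \ref{euler} prove Theorem \ref{main} for odd $N$.

\section{Even $N$}\label{sec:even}

Two changes are needed when $N$ is even. First, the degree no longer determines the signs. So we give objects an independent $\Z/2$ grading for which the differential is odd, and forget it after taking cohomology.

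Second, $\Lambda_n$ now has an odd number of generators, and
\[ p_N = \sum_{i<N/2} \varepsilon_i\, g_i + \tfrac N2\, \varepsilon_{N/2}^2 . \]
We give each oval an extra variable $z$ of degree $N$. We let $\Theta$ be the Koszul factorization of $p_N - \frac N2 z^2$ over $\Lambda_n[z]$, with last factor $\big(\varepsilon_{N/2} - z,\ \frac N2 (\varepsilon_{N/2}+z)\big)$. For a plat we adjoin $z_1,\dots,z_m$ to the coefficients and use the potential $W - \frac N2 \sum z_i^2$. At each end of the plat, the $m$ ovals use these $m$ variables. In move (d), the two new ovals share the new variable.

The complex $\End(\Theta)$ is the Koszul complex on a regular sequence generating the augmentation ideal of $\Lambda_n[z]$. So \eqref{knorrer} holds with $\Lambda_n[z]$ in place of $\Lambda_n$. With this replacement the arguments above apply unchanged. In Section \ref{sec:euler}, each $z_i$ contributes the regular factor $1/(1-q^N) = 1/2$.

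It remains to see that the assignment of variables to ovals does not matter. Exchanging the variables of two ovals affects only the last factors of their copies of $\Theta$. Before and after the exchange, the product of these two factors is a Koszul factorization of the same nondegenerate quadratic form in four variables, attached to a maximal isotropic subspace. Any two such are spinor modules for the same split Clifford algebra, and so are isomorphic up to a parity shift. This completes the proof of Theorem \ref{main}. \qed

\end{document}
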